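\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Rem}{Remark}[section]
\newtheorem{Example}{Example}[section]
\numberwithin{equation}{section}

\def\bbe{\mathbb E}
\def\bbp{\mathbb P}
\def\bbr{\mathbb R}
\def\bbz{\mathbb Z}
\def\one{\mathbf 1}
\def\Lip{\mathrm{Lip}}

\begin{document}

\title{On the Top Rows of Young Tableaux Generated by\\
Markov Chains and Chaotic Orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Consider a stationary, rapidly mixing real sequence with a
continuous marginal law, whose pair distributions satisfy a transversality
condition. We show that the first $k$ rows of the Young tableau of its first
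$n$ terms can be coupled with those of a uniform random permutation, with mean
error $O(n^{\varepsilon})$ for every $\varepsilon>0$. The top rows therefore
converge to the Airy point process, and the length of the longest increasing
subsequence obeys the Baik--Deift--Johansson theorem, with all its moments and
with the same centering and scaling as for independent letters. This applies to
all irreducible aperiodic Markov chains with a bounded transition density, to
Gaussian autoregressive sequences, and to orbits of the doubling, tent,
logistic and Gauss maps. The main step is to show, without exact formulas for
the dependent model, that all nearly longest increasing subsequences lie close
to a small number of curves.
\end{abstract}

\section{Introduction}

Let $LI_n$ be the length of the longest increasing subsequence of
$X_1,\dots,X_n$, and let $LI_n=R^1_n\ge R^2_n\ge\cdots$ be the row lengths of
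the Young tableau given by the Robinson--Schensted--Knuth (RSK) correspondence.
For iid letters with a continuous law, Baik, Deift and Johansson \cite{BDJ}
proved that $(LI_n-2\sqrt n)/n^{1/6}$ converges to the Tracy--Widom law of the
Gaussian unitary ensemble (GUE). Okounkov \cite{Ok}, Borodin, Okounkov and
Olshanski \cite{BOO}, and Johansson \cite{Jo} then showed that the top rows
converge jointly to the Airy point process. For iid letters which are uniform on
a finite alphabet, the limiting shape is the spectrum of a traceless GUE matrix
\cite{TW,Jo}.

Whether these random matrix laws survive dependence among the letters was asked
by Kuperberg \cite{Ku}, who conjectured that they do for cyclic Markov chains.
Chistyakov and G\"otze \cite{ChG} settled the two-letter case. For a general
finite alphabet, Houdr\'e and Litherland \cite{HL} identified the limiting shape
as a functional of a Brownian motion whose covariance depends on the transition
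matrix. Houdr\'e and Kidonakis \cite{HK} recently gave three-letter chains for
which the limit of $LI_n$ is not the largest eigenvalue of any centered Gaussian
$3\times 3$ Hermitian matrix. On a fixed finite alphabet, then, there is no
universality.

Much less is known for dependent letters with a continuous law. The relevant
letters then number about $\sqrt n$ and are selected by a global optimization,
so an invariance principle for letter counts does not apply. The closest result
we know is due to Iwao, Nakamura and Nakano \cite{INN}. Using the symbolic
structure of the doubling and tent maps, they proved that
$\bbe LI_n\sim2\sqrt n$ for their orbits. Tracy--Widom limits have been proved
outside exactly solvable models in other settings, such as last passage
percolation in thin rectangles \cite{BS,BM} and conjugation-invariant
permutations with few cycles \cite{Ka}. For a Markov chain or a chaotic orbit
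with a continuous marginal, we know of no earlier result giving even the order
of the fluctuations.

We prove that for continuous alphabets universality does hold, in a strong form.
Under a mixing condition and a condition on pairs of letters, dependence moves
the top rows by $O(n^\varepsilon)$, far less than their fluctuations $n^{1/6}$.
No cyclicity, reversibility or smallness of the dependence is assumed. In
particular, for a uniform $x\in[0,1]$, the longest increasing subsequence of
$(2^ix \bmod 1)_{i\le n}$ has Tracy--Widom fluctuations.

The proof interpolates between the given word and a Poisson process. As in the
Chen--Stein method \cite{AGG}, the error comes from pairs of letters which are
close in time. Here such a pair matters only if both letters lie on nearly
optimal paths, and so we must show that these paths occupy very little room.
Several known ideas enter this step. The coarse graining is in the manner of
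Deuschel and Zeitouni \cite{DZ}, and the control of paths by curvature goes back
to Newman \cite{Ne} (see also \cite{Jo2}). Small changes of measure are a
standard source of anti-concentration \cite{Ch,DEP}, and our counting argument
is akin to the isolation lemma of \cite{MVV}.

Section 2 gives the hypotheses and the main theorem. Section 3 expresses the
rows through paths in a planar point process and sets up the interpolation.
Nearly optimal paths are shown to be almost straight in Section 4, and to be
covered by few curves in Section 5. The main theorem is proved in Section 6,
together with a directed landscape limit. Section 7 checks the hypotheses for
Markov chains, Gaussian sequences and interval maps, and Section 8 lists some
remaining questions.

\section{Mixing Words}

Let $(X_i)_{i\in\bbz}$ be a stationary real sequence with continuous
distribution function $F_X$. Set $U_i=F_X(X_i)$, so that $U_i$ is uniform on
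$[0,1]$. For integers $m,b\ge1$, let $\beta(m,b)$ be the total variation
distance between the joint law of the two blocks
\[
(\lceil mU_i\rceil)_{-m\le i\le0}\qquad\text{and}\qquad
(\lceil mU_i\rceil)_{b\le i\le b+m}
\]
and the product of their laws. We make two assumptions.

\begin{itemize}
\item[(M)] For all $c,p>0$, $\ \sup_{b\ge m^c}\beta(m,b)=O(m^{-p})$ as
$m\to\infty$.
\item[(T)] There is $\theta\in(0,1]$ such that, for every $c\in(0,1)$ and some
constant $C_c$,
\[
\bbp(|U_j-\varphi(U_0)|\le w)\le C_c\,w^{1-c}
\]
for all $j\ge1$, all $w>0$, and all $\varphi:\bbr\to\bbr$ such that
$u\mapsto\varphi(u)-u$ is $\theta$-Lipschitz.
\end{itemize}

Condition (M) holds if $(X_i)$ is $\beta$-mixing faster than any power. Since it
concerns only rounded values, it also allows deterministic dynamics. Condition
(T) says that the law of $(U_0,U_j)$ does not concentrate near curves of slope
close to $1$. This law may be singular.

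Let $\mathfrak a_1>\mathfrak a_2>\cdots$ be the points of the Airy point
process, so that $\mathfrak a_1$ has the GUE Tracy--Widom law.

\begin{theorem}\label{main}
Assume {\rm (M)} and {\rm (T)}, and let $k\ge1$ and $\varepsilon>0$. There is a
constant $C$ such that, for every $n$, the shape $(R^r_n)_{r\ge1}$ of the Young
tableau of $X_1,\dots,X_n$ can be coupled with the shape
$(\lambda^r_n)_{r\ge1}$ of a uniform random permutation of $\{1,\dots,n\}$ so
that
\begin{equation}\label{coupling}
\bbe\max_{r\le k}|R^r_n-\lambda^r_n|\le Cn^{\varepsilon}.
\end{equation}
Consequently,
\begin{equation}\label{airy}
\left(\frac{R^1_n-2\sqrt n}{n^{1/6}},\dots,\frac{R^k_n-2\sqrt n}{n^{1/6}}\right)
\Rightarrow(\mathfrak a_1,\dots,\mathfrak a_k).
\end{equation}
Moreover, every moment of $(LI_n-2\sqrt n)/n^{1/6}$ converges to the
corresponding moment of $\mathfrak a_1$. In particular,
$\operatorname{Var}LI_n\sim n^{1/3}\operatorname{Var}\mathfrak a_1$.
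\end{theorem}

\begin{Rem}
Mixing alone is not enough. Let a Markov chain keep its value with probability
$p\in(0,1)$ and otherwise take a fresh uniform value. Then (M) holds. Choose a
longest increasing subsequence of the distinct values, and keep all the
repetitions. This gives a weakly increasing subsequence of length
$(2+o(1))\sqrt{n/(1-p)}$, so even the centering in \eqref{airy} fails.
\end{Rem}

We use two results about independent letters. The first is that \eqref{airy}
holds for $(\lambda_n^r)$ \cite{Ok,BOO,Jo}. The second is that all moments of
$(\lambda_n^1-2\sqrt n)/n^{1/6}$ converge \cite[Theorem 1.2]{BDJ}. A
\emph{chain} is a set of points of the plane which is strictly increasing in
both coordinates. By conditioning on the number of points, the second result
shows that the longest chain of a unit-rate Poisson process in a rectangle $S$
of area $|S|$ satisfies
\begin{equation}\label{poismom}
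\bbe\bigl|L_{\rm Poi}(S)-2\sqrt{|S|}\bigr|^p\le C_p(1+|S|)^{p/6},\qquad p\ge1 .
\end{equation}

\section{Combinatorics and Interpolation}

Fix $k\ge1$, an integer $D\ge6$ and $c\in(0,10^{-8})$, and set
\[
N=\sqrt n,\qquad m=n^D,\qquad b=\lceil n^c\rceil .
\]
Throughout, $n$ is large. Constants $C$ may depend on $k,D,c$ and the law of the
sequence. They do not depend on $n$, on the rectangles considered, or on the
parameter $s$ introduced below. A quantity is \emph{negligible} if it is
$O(n^{-p})$ for every $p$, with the same uniformity. An event holds \emph{with
overwhelming probability} (w.o.p.) if its complement has negligible
probability.

Let $\xi_i,\zeta_i$ be iid uniform on $(0,1)$ and independent of the word. Put
\[
\tilde U_i=\frac{\lceil mU_i\rceil-\xi_i}{m},\qquad
P_i=\Bigl(\frac{i-\zeta_i}{N},\,N\tilde U_i\Bigr).
\]
For $1\le i\le n$, the point $P_i$ is uniform in the $i$th \emph{column}
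$((i-1)/N,i/N)\times(0,N)$, which has area $1$. We call the first coordinate
time. By (T),
\begin{equation}\label{round}
\bbp\bigl((X_i)_{i\le n}\text{ and }(\tilde U_i)_{i\le n}
\text{ are ordered differently}\bigr)\le Cn^2m^{-1/2}.
\end{equation}
The hypotheses will be used in the following form.

\begin{itemize}
\item[(M$'$)] If $E_1,\dots,E_q\subset\{1,\dots,n\}$ satisfy
$\min E_{j+1}-\max E_j\ge b$, then the joint law of the families
$(P_i)_{i\in E_j}$ is within negligible total variation distance of the product
of their laws.
\item[(T$'$)] For $j\ge1$, $w\ge1$ and $\varphi$ as in (T),
$\ \bbp(|N\tilde U_j-\varphi(N\tilde U_0)|\le w)\le bw/N$.
\end{itemize}
Indeed, (M$'$) follows by decoupling the sets one at a time. Since
$|\tilde U_i-U_i|\le1/m$, the probability in (T$'$) is at most
$C(4w/N)^{1-c}\le bw/N$. When we call variables independent ``by (M$'$)'', we
first pass to the product law, at a negligible cost.

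Let $S\subset(0,N)^2$ be an open rectangle and let $r\le k$. A \emph{path} is
the graph of a continuous, strictly increasing function joining the lower left
and upper right corners of $S$. For a finite set $\omega$, let
$V(\omega)=V_{S,r}(\omega)$ be the largest number of points of $\omega\cap S$
covered by $r$ paths, or equivalently by $r$ chains. By Greene's theorem
\cite{Gr}, outside the event in \eqref{round},
\begin{equation}\label{greene}
R^1_n+\dots+R^r_n=V_{(0,N)^2,\,r}(\{P_1,\dots,P_n\}).
\end{equation}
A \emph{$K$-path} is a member of a family of $r$ paths which covers at least
$V(\omega)-K$ points of $\omega\cap S$. Let $A_K(\omega)$ be the union of all
$K$-paths.

\begin{lemma}\label{comb}
{\rm (i)} If $\omega$ and $\omega'$ differ by at most $K'$ points, then
$A_K(\omega)\subset A_{K+K'}(\omega')$.

{\rm (ii)} Adding a point $z$ to $\omega$ raises $V$ by $0$ or $1$, and by $0$
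if $z\notin A_0(\omega)$.
\end{lemma}

\begin{proof}
Adding or deleting a point increases the deficit of a fixed family by at most
$1$, which gives (i). If adding $z$ raises $V$, then an optimal family for
$\omega\cup\{z\}$ passes through $z$ and covers $V(\omega)$ points of $\omega$.
This gives (ii).
\end{proof}

For $s\in[0,1]$, form $\omega_s$ by keeping each of $P_1,\dots,P_n$
independently with probability $1-s$, and adding an independent Poisson process
of rate $s$ on $(0,N)^2$. Thus $\omega_0$ is the word, $\omega_1$ is a Poisson
process, and the mean measure of every $\omega_s$ is Lebesgue measure. Let $Q_i$
be uniform in the $i$th column and independent of everything else. Write
\[
\omega^i_s=\omega_s\setminus\{P_j:|j-i|\le b\},\qquad
\Delta_zF(\omega)=F(\omega\cup\{z\})-F(\omega).
\]

\begin{lemma}\label{deriv}
Let $F$ be bounded and measurable, with $|\Delta_zF|\le1$. Up to a negligible
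error,
\begin{align}
\frac{d}{ds}\bbe F(\omega_s)
&=\sum_{i=1}^n\bbe\bigl[\Delta_{Q_i}F(\omega_s)-\Delta_{Q_i}F(\omega^i_s)\bigr]
\nonumber\\
&\qquad-\sum_{i=1}^n\bbe\bigl[\Delta_{P_i}F(\omega_s\setminus\{P_i\})
-\Delta_{P_i}F(\omega^i_s)\bigr].\label{derivf}
\end{align}
\end{lemma}

\begin{proof}
Differentiate in the retention probabilities and in the Poisson rate (for the
latter, see \cite[Chapter 19]{LP}). This gives
\[
\frac{d}{ds}\bbe F(\omega_s)=\sum_i\bbe\bigl[\Delta_{Q_i}F(\omega_s)
-\Delta_{P_i}F(\omega_s\setminus\{P_i\})\bigr].
\]
By (M$'$), $P_i$ is independent of $\omega^i_s$, and it has the law of $Q_i$.
Hence $\bbe\Delta_{P_i}F(\omega^i_s)-\bbe\Delta_{Q_i}F(\omega^i_s)$ is
negligible.
\end{proof}

The terms of \eqref{derivf} will be bounded by counting close pairs. For a
deterministic set $A$, define
\[
\chi(A)=\sum_{|i-j|\le b}\bbp(Q_i\in A,\,P_j\in A)
+\sum_{0<|i-j|\le b}\bbp(P_i\in A,\,P_j\in A).
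\]
A first application is a local Poisson approximation. For $1\le H\le N$ and
integers $u,v\ge0$, let
\[
B^H_{u,v}=\bigl([uH,(u+1)H]\times[vH,(v+3)H]\bigr)\cap(0,N)^2 .
\]

\begin{lemma}\label{local}
For each $H$ there is a deterministic set of at most $Cb^2H^3$
\emph{exceptional} values of $v$ such that, for all other $v$ and all $u$, the
laws of $\omega_s\cap B^H_{u,v}$ and $\omega_1\cap B^H_{u,v}$ are within total
variation distance $3/H$.
\end{lemma}

\begin{proof}
Let $F$ be the indicator of an event depending only on the points in
$B=B^H_{u,v}$. Each bracket in \eqref{derivf} is at most $2$ in absolute value.
It vanishes unless the added point and one of the removed points both lie in
$B$. So the distance is at most $2\chi(B)$ plus a negligible term. With
$I_v=[vH,(v+3)H]$,
\[
\chi(B^H_{u,v})\le\chi_v:=CHN\Bigl(\frac{bH^2}{N^2}
+\sum_{j=1}^b\bbp(N\tilde U_0\in I_v,\,N\tilde U_j\in I_v)\Bigr).
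\]
By (T$'$) with $\varphi(x)=x$, we have $\sum_{v\le N/H}\chi_v\le Cb^2H^2$.
Declare $v$ exceptional when $\chi_v>1/H$.
\end{proof}

For an interval map, exceptional values occur near periodic points of small
period.

\section{Straightness of the Nearly Optimal Paths}

In this section and the next we fix $s\in[0,1]$ and write $\omega=\omega_s$. Let
$L(S)$ be the size of the longest chain in $\omega\cap S$. We use the scales
\[
K=10b,\qquad a=b^{100},\qquad\delta=10^{-3},\qquad\ell=a^{20/\delta}.
\]
Since $c<10^{-8}$, we have $\ell^6\le\sqrt N$.

\begin{lemma}\label{lln}
W.o.p., for every $\tau\ge a$ and every rectangle $S\subset(0,N)^2$ with both
sides at most $\tau$,
\[
\bigl|L(S)-2\sqrt{|S|}\bigr|\le\tau^{0.99}.
\]
\end{lemma}

\begin{proof}
We begin with a crude bound: w.o.p., for all rectangles $S$,
\begin{equation}\label{crude}
L(S)\le Cb\bigl(\sqrt{|S|}+b\bigr).
\end{equation}
We may take the corners of $S$ in $N^{-1}\bbz^2$, since enlarging $S$ to this
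grid adds $O(1)$ to its area. Split the $P_i$ according to $i \bmod b$. Within a
class the points are independent by (M$'$). The expected number of chains of $p$
points in $S$ from one class, or from the Poisson part, is at most
$|S|^p/(p!)^2$. This is at most $e^{-b}$ for $p\ge5\sqrt{|S|}+b$, and
\eqref{crude} follows.

Because $b\le\tau^{1/100}$, it suffices to prove the lemma when $\tau\le2N$ is a
power of $2$, with the error $Cb\tau^{39/40}$. Put $H=\tau^{1/10}$ and
$q=\tau/H$. The grid of mesh $H$ defines vertical \emph{strips}, horizontal
\emph{bands}, and squares. A band is exceptional if its index is exceptional in
Lemma \ref{local}. Call a square in a non-exceptional band \emph{bad} unless all
rectangles $S'\subset(0,N)^2$ contained in it satisfy
\begin{equation}\label{goodsq}
\bigl|L(S')-2\sqrt{|S'|}\bigr|\le C\sqrt H .
\end{equation}
For a Poisson process, \eqref{goodsq} fails with probability at most $C/H$. To
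see this, apply \eqref{poismom} with $p=30$ to the $O(H^4)$ relevant rectangles
with integer corners, and note that rounding the corners changes $\sqrt{|S'|}$
by $O(\sqrt H)$. By Lemma \ref{local}, a given square is bad with probability at
most $C/H$.

Strips of the same parity are independent by (M$'$). Consider an array of $O(q)$
by $O(q)$ squares, and let $p\le q$. There are at most $(Cq/p)^{2p}$ weakly
increasing sequences of $p$ squares in distinct strips of one parity. Thus the
probability that some such sequence consists of bad squares is at most
$(Cq^2/(p^2H))^p$. This is negligible when $p$ is a large constant multiple of
$qH^{-1/2}$. Hence, w.o.p., every increasing curve with both extents at most
$\tau$ meets bad squares in at most $CqH^{-1/2}$ strips.

Take an increasing curve across $S$. Discard its parts in these strips and in
the exceptional bands, and apply \eqref{crude} to the bounding rectangle of each
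discarded part. By the Cauchy--Schwarz inequality, the discarded parts carry at
most
\[
Cb\tau H^{-1/4}+Cb^2qH^{-1/2}+Cb^2H^2\sqrt\tau+Cb^4H^3\le Cb\tau^{39/40}
\]
points. The grid cuts the rest of the curve into $O(q)$ pieces, whose bounding
rectangles $S_j$ satisfy \eqref{goodsq} and $\sum_j\sqrt{|S_j|}\le\sqrt{|S|}$.
Since $q\sqrt H\le\tau^{39/40}$, the upper bound follows.

For the lower bound, take the curve to be the diagonal of $S$. The quantity
$\sqrt{|S'|}$ is additive along the diagonal, and the same Cauchy--Schwarz
estimate shows that the discarded parts account for at most $C\tau^{39/40}$ of
it. Now concatenate longest chains from the remaining rectangles.
\end{proof}

Call a rectangle $S_0=(t_0,t_1)\times(x_0,x_1)\subset(0,N)^2$ \emph{admissible}
if its width $T=t_1-t_0$ is at least $\sqrt N$ and its height differs from $T$
by at most $T^{3/4}$. Until the end of Section 5, we fix an admissible $S_0$ and
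$r\le k$, and paths refer to $V=V_{S_0,r}$. We identify a path with the function
$\Gamma$ of which it is the graph.

\begin{proposition}\label{straight}
W.o.p., every $K$-path $\Gamma$ has the following properties for all
$\tau\ge a$.

{\rm (i)} $|\Gamma(t')-\Gamma(t)-(t'-t)|\le\tau^{1-\delta}$ whenever
$|t'-t|\le\tau$.

{\rm (ii)} Over any subinterval of $[t_0,t_1]$ of length $\tau$, the path carries
between $\tau$ and $3\tau$ points of $\omega$.
\end{proposition}

\begin{proof}
Work on the event of Lemma \ref{lln}. Consider an arc of $\Gamma$ whose bounding
rectangle $S$ has sides at most $\tau$. We claim that
\begin{equation}\label{arc}
\text{the arc carries at least }\ 2\sqrt{|S|}-C\tau^{1-1/300}\ \text{ points.}
\end{equation}
Let $M=\lceil\tau^{1/300}\rceil$, and divide $S$ into an $M^2\times M^2$ array of
congruent rectangles. The main diagonal of the array and the $M-1$ diagonals
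above it give $M$ disjoint chains, each of size at least
$2\sqrt{|S|}(1-1/M)-M^2\tau^{0.99}$. The other $r-1$ paths in the family of
$\Gamma$ cover at most $3k\tau$ points of $S$. So one of the $M$ chains shares at
most $3k\tau/M$ points with them. Rerouting the arc through that chain cannot
improve the family by more than $K$, and this proves \eqref{arc}.

Now suppose that the arc lies over an interval of length $t\ge a$, and that its
chord has slope in $[1/2,2]$. Let a point of the arc divide the two sides of $S$
in proportions $\alpha$ and $\alpha'$. Apply Lemma \ref{lln} on each side of the
point, and use
\[
\sqrt{\alpha\alpha'}+\sqrt{(1-\alpha)(1-\alpha')}\le1-\tfrac12(\alpha-\alpha')^2 .
\]
Comparison with \eqref{arc} gives $|\alpha-\alpha'|\le Ct^{-1/600}$. Thus the
arc stays within $Ct^{1-1/600}$ of its chord, and the chords over the two halves
of the interval have slopes within $Ct^{-1/600}$ of the original slope.

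The chord over $[t_0,t_1]$ has slope $1+O(T^{-1/4})$. Bisect repeatedly and sum
the geometric series of errors. On every dyadic subinterval of length $t\ge a$,
the chord has slope $1+O(t^{-1/600})$, and so $\Gamma-\mathrm{id}$ oscillates by
$O(t^{1-1/600})$. An interval of length at most $\tau$ is covered by at most two
dyadic subintervals with lengths in $[a,2\tau]$. This proves (i). Then (ii)
follows from (i), \eqref{arc} and Lemma \ref{lln}.
\end{proof}

We shall also need room to insert new points into a $K$-path.

\begin{lemma}\label{gaps}
W.o.p., over any subinterval of $[t_0,t_1]$ of length $\tau\ge a^5$, every
$K$-path has at least $\tau/(5a)$ pairs of consecutive points of $\omega$ whose
two coordinate differences both lie in $[a^{-4},3a]$.
\end{lemma}

\begin{proof}
Call the box $B^a_{u,v}$ \emph{crowded} if two of its points differ by less than
$a^{-4}$ in some coordinate. For a Poisson process this has probability at most
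$C/a$, by counting pairs. By Lemma \ref{local}, the same bound holds for
$\omega$ if $v$ is not exceptional.

The interval contains $q\ge\tau/a-2$ consecutive strips of width $a$. By
Proposition \ref{straight}, the part of $\Gamma$ over strip $u$ lies in
$B^a_{u,v_u}$, where $v_u=\lfloor\Gamma(ua)/a\rfloor$. Moreover
$v_{u+1}-v_u\in\{0,1,2\}$ and $v_{u+2}>v_u$. So at most $Cb^2a^3\le q/4$ of the
$v_u$ are exceptional.

Given the first box, there are at most $3^q$ sequences $(v_u)$. Strips of the
same parity are independent by (M$'$). Hence the probability that some sequence
has at least $q/2$ crowded non-exceptional boxes is at most
$2\cdot6^q(C/a)^{q/4}$ plus a negligible term. Therefore, w.o.p., at least $q/4$
of the boxes along every $K$-path are not crowded. Each of them contains two
consecutive points of the path, by Proposition \ref{straight}(ii).
\end{proof}

\section{Fine Structure of the Nearly Optimal Paths}

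The next proposition is the heart of the proof. It says that at any given time
the nearly optimal paths occupy only a few locations. The idea is as follows.
Over a short time interval each such path stays in a thin tube. Slightly raising
the density in that tube costs little in probability, but it raises the optimum.
If several tubes are boosted in this way, they can be recovered one after another
by inspecting optimal families. So there cannot be many tubes to choose from.
Since the estimate must hold down to $s=0$, we cannot boost by adding Poisson
points. We resample whole blocks of the word instead.

\begin{proposition}\label{width}
W.o.p., for every $t\in[t_0,t_1]$ there is a set of at most $\ell^6$ numbers such
that, for every $K$-path $\Gamma$, the value $\Gamma(t)-t$ is within $\ell$ of
one of them.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to independent blocks.}
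Let $B=\ell^3$. A \emph{slab} is a run of columns, lying over an interval
$I\subset[t_0,t_1]$, made of $M+1$ short blocks of $b$ columns alternating with
$M$ long blocks of $B$ columns. Here $M$ is fixed so that
$\ell/2\le|I|\le\ell$. There are at most $n$ slabs, and every $t$ is within
$2\ell$ of the left end $t_I$ of one of them. By Proposition \ref{straight}(i),
it suffices to fix a slab and to show that, w.o.p.,
$\lfloor\Gamma(t_I)-t_I\rfloor$ takes at most $\ell^6$ values.

Let $O$ be the part of $\omega$ outside the slab, let $Z_j$ be its part in the
$j$th long block, and write $Z=(Z_1,\dots,Z_M)$. Put $\kappa=4k\ell$. For a list
$z=(z_1,\dots,z_M)$ of configurations in the long blocks, let $\tilde V(z)$ be
the largest size of a union of $r$ chains in
$(O\cup z_1\cup\dots\cup z_M)\cap S_0$ having at most $\kappa$ points in the
slab. This function is increasing in $z$. For $y\in\bbz$, define the tube
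\[
T_y=\{(t,x):t\in I,\ |x-t-y|\le2\ell^{1-\delta}\}.
\]
Call $y$ \emph{active for $z$} if there are $r$ chains in
$(O\cup z_1\cup\dots\cup z_M)\cap S_0$ such that:
\begin{itemize}
\item[(a)] their union has at least $\tilde V(z)-b^3$ points, at most $3k\ell$
of which lie in the slab;
\item[(b)] there are at least $\ell/(10a)$ open squares of side $a^{-4}$ in
$T_y\cap S_0$, with disjoint time projections, such that the first chain remains
a chain whenever at most one point from each square is added to it.
\end{itemize}

We check that, w.o.p., $y=\lfloor\Gamma(t_I)-t_I\rfloor$ is active for $Z$ for
every $K$-path $\Gamma$. Over $I$, each path in the family of $\Gamma$ lies in a
rectangle $I\times[v\ell,(v+3)\ell]$ with $v\in\bbz$. The mean number of
short-block points in such a rectangle is at most $6b\ell^2/B\le1$. Split these
points into residue classes modulo $b$ and the Poisson part. By (M$'$), each of
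these $b+1$ groups has at most $b$ points, w.o.p. So deleting the short blocks
costs the family at most $kb(b+1)$ points. Since $\tilde V(Z)\le V(\omega)$,
this and Proposition \ref{straight}(ii) give (a). For (b), place one square in
each gap given by Lemma \ref{gaps}. These squares lie in $T_y$ by Proposition
\ref{straight}(i).

Let $W$ be the number of integers which are active for $Z$. It remains to prove
that $W\le\ell^6$ w.o.p. By (M$'$), we may assume that $O,Z_1,\dots,Z_M$ are
independent. We condition on $O$ from now on, and denote the law of $Z_j$ by
$\mu_j$.

\medskip\noindent\emph{Step 2: a counting bound.}
Say that a block configuration \emph{hits} $y$ if it has at most $3B$ points and
one of them lies in $T_y$. A point lies in at most $\ell$ tubes, so a block
configuration hits at most $3\ell^4$ integers. Set
\[
\eta=b^{-2}\ell^{\delta/2-1}.
\]
Independently of $Z$, give the long blocks iid colors
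$\sigma_j\in\{0,1,\dots,b\}$, each nonzero color having probability $\eta$.
Write $[b]=\{1,\dots,b\}$. For $\mathbf y=(y_1,\dots,y_b)\in\bbz^b$, define the
disjoint sets
\[
J_i=\{j:\sigma_j=i,\ Z_j\text{ hits }y_i\},\qquad i\in[b].
\]
For $E\subset[b]$, let $Z^E$ be obtained from $Z$ by emptying the blocks in
$\bigcup_{i\in E}J_i$. Call $\mathbf y$ \emph{decodable} if
\[
\tilde V(Z^{[b]\setminus\{i\}})>\tilde V(Z^{[b]})\qquad\text{for every }i\in[b].
\]
We claim that, for every realization of $Z$ and of the colors,
\begin{equation}\label{count}
\#\{\mathbf y:\mathbf y\text{ is decodable}\}\le(3\kappa\ell^4)^b .
\end{equation}

To prove this, reveal the coordinates of a decodable $\mathbf y$ one at a time.
Suppose that $(y_i)_{i\in E}$ is known, where $E\ne[b]$. This determines $Z^E$.
Select an optimal family for $\tilde V(Z^E)$ by a fixed rule. By monotonicity,
$\tilde V(Z^E)>\tilde V(Z^{[b]})$. So this family uses a block $j\in J_i$ for
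some $i\notin E$. The family uses at most $\kappa$ blocks, so there are at most
$\kappa$ choices for $j$. The color of $j$ then gives $i$, and $y_i$ is one of
the at most $3\ell^4$ integers hit by $Z_j$. After $b$ steps $\mathbf y$ is
determined, which proves \eqref{count}.

\medskip\noindent\emph{Step 3: a change of measure.}
Fix $\mathbf y$, and let $Z'$ be a copy of $Z$ independent of everything else.
Define $Z^-_j=Z'_j$ if $j\in\bigcup_iJ_i$, and $Z^-_j=Z_j$ otherwise. Let
$\nu(z_j)=\#\{i:z_j\text{ hits }y_i\}\le b$ and $\bar\nu_j=\bbe\nu(Z_j)$. The
$Z^-_j$ are independent, and the law of $Z^-_j$ has density
\[
\rho_j(z_j)=1-\eta(\nu(z_j)-\bar\nu_j)\in[1/2,2]
\]
with respect to $\mu_j$. Given $Z^-$, the pairs $(Z_j,\sigma_j)$ are independent,
and
\begin{equation}\label{cond}
\bbp(j\in J_i,\ Z_j\in dz_j\mid Z^-)
=\frac{\eta}{\rho_j(Z_j^-)}\,\one\{z_j\text{ hits }y_i\}\,\mu_j(dz_j).
\end{equation}

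For each $y$, the number of blocks $Z_j$ which hit $y$ is a sum of independent
indicators, with mean at most $|T_y|\le4\ell^{2-\delta}$. Let $\mathcal G$ be
the event that, for every $y$, this number exceeds its mean by at most
$b\ell^{1-\delta/2}$. This event does not depend on $\mathbf y$, and it holds
w.o.p.\ by Bernstein's inequality. On $\mathcal G$,
\[
\sum_j(\nu(Z_j)-\bar\nu_j)\le\frac1\eta,\qquad
\sum_j(\nu(Z_j)-\bar\nu_j)^2\le b\sum_j(\nu(Z_j)+\bar\nu_j)
\le9b^2\ell^{2-\delta}\le\frac1{\eta^2}.
\]
Since $\log(1-x)\ge-x-x^2$ for $|x|\le1/2$, we obtain
$\prod_j\rho_j(Z_j)\ge e^{-2}$ on $\mathcal G$. Therefore
\begin{equation}\label{change}
\bbp(\text{all }y_i\text{ are active for }Z^-)
\ge e^{-2}\,\bbp(\mathcal G,\ \text{all }y_i\text{ are active for }Z).
\end{equation}

\medskip\noindent\emph{Step 4: active tuples are usually decodable.}
Condition on $Z^-$, and suppose that all $y_i$ are active for $Z^-$. Fix $i$,
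together with chains and squares satisfying (a) and (b) for $y_i$. By
\eqref{cond}, a given block belongs to $J_1\cup\dots\cup J_b$ with probability
at most $2\eta b\cdot B\ell/N\le\ell^4/N$. So, except with probability
$3k\ell^5/N$, the chains use no such block, and they are then present in
$O\cup Z^{[b]}$.

The time projection of each square contains at least $a^{-4}N/(2B)$ long blocks.
Consider one of them, and let $Y$ be its number of points in the square under
the law $\mu_j$. Then $\bbe Y=a^{-4}B/N\le1$, and (M$'$) gives
$\bbe Y^2\le3b\,\bbe Y$. A block has more than $3B$ points with negligible
probability. By the second moment inequality,
\[
\mu_j(Y\ge1\text{ and the block hits }y_i)\ge\frac{a^{-4}B}{4bN}.
\]
By \eqref{cond}, the square thus contains a point of $\bigcup_{j\in J_i}Z_j$
with conditional probability at least $\eta a^{-8}/(32b)$. Here we use only the
blocks within its time projection, so these events are independent for different
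squares. The mean number of squares filled in this way is at least
\[
\frac{\ell}{10a}\cdot\frac{\eta a^{-8}}{32b}
=\frac{\ell^{\delta/2}}{320\,a^9b^3}=\frac{b^{97}}{320}.
\]
Hence, w.o.p., at least $b^3+1$ squares are filled. Add one point from each of
$b^3+1$ filled squares to the first chain. The resulting family has at most
$\kappa$ points in the slab, and it shows that
\[
\tilde V(Z^{[b]\setminus\{i\}})>\tilde V(Z^-)\ge\tilde V(Z^{[b]}).
\]
A union bound over $i\in[b]$ shows that $\mathbf y$ is decodable with
conditional probability at least $1/2$.

\medskip\noindent\emph{Step 5: conclusion.}
Sum over $\mathbf y$, using \eqref{count}, Step 4 and \eqref{change}. We get
\[
(3\kappa\ell^4)^b\ge\sum_{\mathbf y}\bbp(\mathbf y\text{ is decodable})
\ge\frac{1}{2e^{2}}\,\bbe\bigl[W^b\one_{\mathcal G}\bigr].
\]
Thus $\bbp(W>\ell^6,\mathcal G)\le2e^2(12k/\ell)^b$, which is negligible.
\end{proof}

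Nearly optimal paths may branch and merge many times. Even so, Propositions
\ref{straight} and \ref{width} imply that their union lies near a few curves.
For $f:\bbr\to\bbr$, put
\[
\mathcal N(f)=\{(t,x):|x-t-f(t)|\le2\ell\}.
\]

\begin{proposition}\label{cover}
There is an absolute constant $C_0$ such that, w.o.p., $A_K(\omega)$ is contained
in a union of at most $n^{C_0c\log(1/c)}$ sets $\mathcal N(f)$, where each $f$
is $\theta/3$-Lipschitz.
\end{proposition}

\begin{proof}
The argument is deterministic on the events of the two propositions. Let
$d_0=\ell$ and $d_{j+1}=d_j^{1+\delta/2}$, and let $j_*$ be the first index with
$d_{j_*}\ge N$. Then $j_*$ is at most an absolute constant times $\log(1/c)$. By
downward induction we construct families $\mathcal F_j$ of at most
$(2\ell^6)^{j_*-j}$ functions, each $9d_j^{-\delta/2}$-Lipschitz, with the
following property. For every $K$-path $\Gamma$ and every $t\in[t_0,t_1]$,
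\begin{equation}\label{induct}
|\Gamma(t)-t-f(t)|\le2d_j\quad\text{for some }f\in\mathcal F_j .
\end{equation}
We may take $\mathcal F_{j_*}=\{0\}$.

Given $\mathcal F_{j+1}$, partition $\bbr$ into intervals of length
$\tau=d_j^{1+\delta}$. On each of them, $\Gamma(t)-t$ oscillates by at most
$\tau^{1-\delta}\le d_j$. By Proposition \ref{width}, each interval therefore has
a list of at most $\ell^6$ numbers which approximates all the values
$\Gamma(t)-t$ on that interval to within $2d_j$.

Fix $f\in\mathcal F_{j+1}$. In each list, keep only the numbers $y$ such that
$|y-f(t)|\le4d_{j+1}$ for some $t$ in the interval. Then pad the list to length
$\ell^6$ with a value taken by $f$ on the interval. For each parity and each
$p\le\ell^6$, define a function which equals the $p$th listed number on every
interval of that parity, and which interpolates linearly on the other intervals.
Its Lipschitz constant is at most
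\[
\frac{8d_{j+1}+3\tau\,\Lip(f)}{\tau}
\le8d_j^{-\delta/2}+27d_{j+1}^{-\delta/2}\le9d_j^{-\delta/2}.
\]
Let $\mathcal F_j$ consist of these $2\ell^6$ functions for each
$f\in\mathcal F_{j+1}$. If $\Gamma(t)-t$ is within $2d_{j+1}$ of $f(t)$, then
the listed number approximating it was kept. So \eqref{induct} holds. The family
$\mathcal F_0$ has the required properties, since $\ell$ is a fixed power of $b$.
\end{proof}

\section{The Limiting Shape of the Top Rows}

Transversality now shows that few close pairs fall near the covering curves.

\begin{lemma}\label{pairs}
Suppose that $A$ is contained in a union of $G$ sets $\mathcal N(f)$, where each
$f$ is $\theta/3$-Lipschitz. Then $\chi(A)\le Cb^2\ell^2G^2$.
\end{lemma}

\begin{proof}
Each $P_i$ or $Q_i$ lies in $A$ with probability at most $4\ell G/N$. As $Q_i$
and $P_j$ are independent, the first sum in $\chi(A)$ is at most $Cb\ell^2G^2$.

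For the second sum, fix two of the functions $f,g$ and a lag $1\le j\le b$. Put
$\gamma_f(t)=t+f(t)$, $\gamma_g(t)=t+g(t)$ and
$\varphi=\gamma_g\circ\gamma_f^{-1}$. Then $\varphi-\mathrm{id}$ is
$\theta$-Lipschitz. If $P_i\in\mathcal N(f)$ and $P_{i+j}\in\mathcal N(g)$, then
$N\tilde U_i$ and $N\tilde U_{i+j}$ are within $3\ell$ of $\gamma_f(i/N)$ and
$\gamma_g(i/N)$, respectively. It follows that
$|N\tilde U_{i+j}-\varphi(N\tilde U_i)|\le9\ell$. By stationarity and (T$'$),
\begin{align*}
&\sum_i\bbp\bigl(P_i\in\mathcal N(f),\,P_{i+j}\in\mathcal N(g)\bigr)\\
&\qquad\le\bbe\Bigl[\one\{|N\tilde U_j-\varphi(N\tilde U_0)|\le9\ell\}\,
\#\{i:|N\tilde U_0-\gamma_f(i/N)|\le3\ell\}\Bigr]\\
&\qquad\le\frac{9b\ell}{N}\cdot C\ell N .
\end{align*}
Summing over $j,f,g$ completes the proof.
\end{proof}

Let $S_1,\dots,S_k$ be admissible rectangles, which may depend on $n$, and let
$r_1,\dots,r_k\le k$. Write $\mathbf V=(V_{S_1,r_1},\dots,V_{S_k,r_k})$. Give
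$\bbr^k$ the maximum norm. For a Lipschitz function $\Phi:\bbr^k\to\bbr$, let
$\Phi^*(v)$ be its Lipschitz constant on the ball of radius $10b$ about $v$.

\begin{theorem}\label{compare}
Let $\varepsilon>0$. If $c$ is small enough, then for all large $n$, all
$s\in(0,1)$ and all bounded Lipschitz $\Phi$,
\[
\Bigl|\frac d{ds}\bbe\,\Phi(\mathbf V(\omega_s))\Bigr|
\le n^{\varepsilon}\,\bbe\,\Phi^*(\mathbf V(\omega_s))+e_n\Lip(\Phi),
\]
where $e_n$ is negligible.
\end{theorem}

\begin{proof}
In this proof, $A_K$ denotes the union of the sets $A_K$ for the $k$ coordinates
of $\mathbf V$. Apply Lemma \ref{deriv} to $F=\Phi\circ\mathbf V$, normalized by
$\Lip(\Phi)$. Fix $i$, and let
\[
\omega^\circ=\omega_s\setminus\{P_j:|j-i|\le2b\},\qquad
A^\circ=A_{5b}(\omega^\circ).
\]
Let $\Lambda^\circ$ be the Lipschitz constant of $\Phi$ on the ball of radius
$5b$ about $\mathbf V(\omega^\circ)$.

Every configuration in the $i$th brackets of \eqref{derivf} is obtained from
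$\omega^\circ$ by adding at most $5b$ points. By Lemma \ref{comb}, adding a point
outside $A^\circ$ to any configuration of this kind leaves $\mathbf V$
unchanged. So a bracket vanishes if its added point is outside $A^\circ$. It also
vanishes if all its removed points are outside $A^\circ$. Thus the absolute
values of the two brackets sum to at most
\[
2\Lambda^\circ\sum_{j:|j-i|\le b}\bigl(\one\{Q_i,P_j\in A^\circ\}
+\one\{j\ne i,\ P_i,P_j\in A^\circ\}\bigr).
\]

By (M$'$), the family $(P_j)_{|j-i|\le b}$ is independent of $\omega^\circ$. When
taking expectations, we may therefore replace it with a copy which is independent
of all of $\omega_s$. After this replacement we use the bounds
\[
\Lambda^\circ\le\Phi^*(\mathbf V(\omega_s)),\qquad A^\circ\subset A_{10b}(\omega_s),
\]
whose right-hand sides do not depend on $i$. Summing over $i$ gives
\[
\Bigl|\frac d{ds}\bbe\,\Phi(\mathbf V(\omega_s))\Bigr|
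\le2\,\bbe\bigl[\Phi^*(\mathbf V(\omega_s))\,\chi(A_{10b}(\omega_s))\bigr]
+e_n\Lip(\Phi).
\]
We always have $\chi\le Cnb$. By Proposition \ref{cover} and Lemma \ref{pairs},
w.o.p.,
\[
\chi(A_{10b}(\omega_s))\le Cb^2\ell^2n^{2C_0c\log(1/c)},
\]
and this is at most $n^\varepsilon/2$ if $c$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\varepsilon<1/6$. Take $S_i=(0,N)^2$ and $r_i=i$. Integrate
the bound of Theorem \ref{compare} over $s$. By Kantorovich--Rubinstein duality,
the $L^1$-Wasserstein distance between $\mathbf V(\omega_0)$ and
$\mathbf V(\omega_1)$ is $O(n^\varepsilon)$. By \eqref{round} and
\eqref{greene}, the distance between $\mathbf V(\omega_0)$ and
$(R_n^1+\dots+R_n^r)_{r\le k}$ is at most $Cn^3m^{-1/2}\le C$.

An iid uniform sequence also satisfies (M) and (T), and it leads to the same
Poisson process $\omega_1$. The triangle inequality now gives \eqref{coupling},
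after taking successive differences of the partial sums. Then \eqref{airy}
follows from the iid case.

For the moments, fix an integer $p\ge2$. Take $k=1$, $D=2p+4$ and
$\Phi(v)=\min(|v-2N|,n)^p$. Then $\Phi^*\le p(\Phi^{1/p}+10b)^{p-1}$. Put
$h(s)=b^p+\bbe\,\Phi(\mathbf V(\omega_s))$. Theorem \ref{compare} and H\"older's
inequality give $|h'|\le Cn^\varepsilon h^{1-1/p}$. Hence, by \eqref{poismom},
\[
h(0)^{1/p}\le h(1)^{1/p}+Cn^\varepsilon\le Cn^{1/6}.
\]
Together with \eqref{round}, this shows that $(LI_n-2\sqrt n)/n^{1/6}$ is bounded
in every $L^p$. Its moments therefore converge.
\end{proof}

The comparison also identifies the joint limit for varying endpoints. Let
$L_n(x,t;x',t')$ be the size of the longest chain among the points $(i/N,NU_i)$
in the rectangle with corners
\[
(Nt+N^{2/3}x,\ Nt-N^{2/3}x)\quad\text{and}\quad(Nt'+N^{2/3}x',\ Nt'-N^{2/3}x').
\]

\begin{corollary}\label{landscape}
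Under {\rm (M)} and {\rm (T)}, the field
\[
N^{-1/3}\bigl(L_n(x,t;x',t')-2N(t'-t)\bigr),\qquad x,x'\in\bbr,\quad0<t<t'<1,
\]
converges to the directed landscape in finite-dimensional distributions.
\end{corollary}

\begin{proof}
For a unit-rate Poisson process, this convergence is due to Dauvergne and
Vir\'ag \cite[Theorem 1.7 and the remarks following it]{DV}. The rectangles are
admissible for large $n$. With probability tending to $1$, replacing the points
$(i/N,NU_i)$ by the $P_i$ changes each of finitely many values $L_n$ by at most
$2$. Now apply Theorem \ref{compare} with $\varepsilon<1/6$.
\end{proof}

\section{Markov Chains, Gaussian Sequences and Interval Maps}

We first return to Markovian words.

\begin{corollary}\label{markov}
Let $(X_i)$ be a stationary, irreducible, aperiodic Markov chain on $\bbr$ with
an atomless invariant law $\pi$ and transition kernel $p(x,y)\pi(dy)$. Suppose
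that $p$ is bounded or, more generally, that the chain is geometrically ergodic
and $p\in L^q(\pi\otimes\pi)$ for all $q<\infty$. Then the conclusions of Theorem
\ref{main} and Corollary \ref{landscape} hold.
\end{corollary}

\begin{proof}
A bounded density gives Doeblin's condition, and an irreducible aperiodic chain
satisfying this condition is uniformly ergodic \cite[Chapter 16]{MT}. A
stationary, geometrically ergodic chain is exponentially $\beta$-mixing
\cite[Section 3]{Br}. So (M) holds. By Jensen's inequality and stationarity, the
$j$-step density has $L^q$ norm at most $\|p\|_q$. H\"older's inequality then
gives $\bbp(|U_j-\varphi(U_0)|\le w)\le\|p\|_q(2w)^{1-1/q}$, which is (T).
\end{proof}

This includes the continuous analogues of Kuperberg's cyclic chains, namely
random walks modulo $1$ whose steps have a bounded density. In contrast with the
finite-alphabet limits of \cite{HL}, the kernel affects neither the limiting law
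nor the normalization.

For the remaining examples we use a simple criterion.

\begin{lemma}\label{factor}
Let $(Y_i)$ be stationary with $\beta$-mixing coefficients $\beta_Y(d)$, and let
$U_i$ be a fixed function of $(Y_{i+j})_{j\in\bbz}$. Suppose that for each $d$
there is a function $U_0^{(d)}$ of $Y_{-d},\dots,Y_d$ with
$\bbe|U_0-U^{(d)}_0|\le\varepsilon_d$. If $\beta_Y(d)$ and $\varepsilon_d$ decay
faster than any power of $d$, then {\rm (M)} holds.
\end{lemma}

\begin{proof}
Since $U_0$ is uniform, Markov's inequality gives
$\bbp(\lceil mU_0\rceil\ne\lceil mU^{(d)}_0\rceil)\le Cm\sqrt{\varepsilon_d}$.
With $d=\lfloor b/3\rfloor$, it follows that
$\beta(m,b)\le\beta_Y(d)+Cm^2\sqrt{\varepsilon_d}$.
\end{proof}

\begin{Example}
Let $X_i=\sum_j\alpha_jY_{i-j}$, where the $Y_i$ are iid standard normal,
$\sum_j\alpha_j^2=1$, and $\alpha_j$ decays faster than any power of $|j|$. This
covers stationary Gaussian autoregressive and moving average sequences. Lemma
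\ref{factor} gives (M).

The correlations $\varrho_j$ tend to $0$. For $j\ge1$ none of them is $\pm1$,
since otherwise the same would be true at all multiples of $j$. Thus
$\sup_{j\ge1}|\varrho_j|<1$. Given $X_0$, the density of $U_j$ is at most
$(1-\varrho_j^2)^{-1/2}e^{X_0^2/2}$. Therefore
\[
\bbp(|U_j-\varphi(U_0)|\le w)\le\bbe\min\bigl(1,Cwe^{X_0^2/2}\bigr)
\le Cw^{1-c}\,\bbe e^{(1-c)X_0^2/2},
\]
and (T) holds.
\end{Example}

Finally, we consider words in which only the first letter is random.

\begin{corollary}\label{maps}
Let $\mathsf T:[0,1]\to[0,1]$ preserve Lebesgue measure. Suppose that $[0,1]$ is
partitioned, up to a null set, into at most countably many intervals, each mapped
$C^1$-diffeomorphically onto $(0,1)$. Assume that:

{\rm (i)} the inverse branches $h$ of $\mathsf T$ satisfy $|h'|\le\lambda<1$;

{\rm (ii)} the inverse branches $h$ of all iterates of $\mathsf T$ satisfy
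$\sup|h'|\le C\inf|h'|$;

{\rm (iii)} the itinerary through the partition is exponentially $\beta$-mixing.

\noindent Then the conclusions of Theorem \ref{main} and Corollary
\ref{landscape} hold for $U_i=\mathsf T^i(U_0)$, with $U_0$ uniform.
\end{corollary}

\begin{proof}
Extend the itinerary to a two-sided stationary sequence. Its first $d$ symbols
determine $U_0$ to within $\lambda^d$, so Lemma \ref{factor} gives (M). Choose
$\theta$ with $(1+\theta)\lambda<1$, and let $h$ be an inverse branch of
$\mathsf T^j$. The function $y\mapsto y-\varphi(h(y))$ increases at rate at least
$1-(1+\theta)\lambda$. So $\{y:|y-\varphi(h(y))|\le w\}$ has length at most $Cw$,
and its image under $h$ has length at most $Cw\sup|h'|$. By (ii),
$\sum_h\sup|h'|\le C$. Summing over the branches gives (T).
\end{proof}

\begin{Example}
The maps $x\mapsto qx\bmod1$, for integers $q\ge2$, and the tent map have affine
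branches and iid itineraries, so Corollary \ref{maps} applies. In particular, the
estimate $\bbe LI_n\sim2\sqrt n$ of \cite{INN} for the doubling and tent maps
becomes
\[
\bbe LI_n=2\sqrt n+(\bbe\,\mathfrak a_1+o(1))\,n^{1/6}.
\]
The logistic map $4x(1-x)$, started from the arcsine law, is also covered. Indeed
the arcsine distribution function conjugates it to the tent map.
\end{Example}

\begin{Example}
Start the Gauss map $x\mapsto1/x\bmod1$ from its invariant law, and conjugate it
by the distribution function $\log_2(1+x)$. At the point corresponding to $x$,
the derivative of the $d$th inverse branch of the conjugated map has absolute
value
\[
\frac{1+x}{(d+x)(d+1+x)}\le\frac12 .
\]
This is (i). Bounded distortion and the exponential $\psi$-mixing of continued
fraction digits are classical \cite[Chapter 1]{IK}, and they give (ii) and (iii).
\end{Example}

\section{Concluding Remarks}

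We have shown that, for rapidly mixing words with continuous letters and
transversal pair laws, the top of the Young tableau is asymptotically that of a
uniform permutation. Several questions are not answered by our argument.

\medskip\noindent\textbullet\quad
For chains with a bounded transition density, we expect the error in
\eqref{coupling} to be at most logarithmic. The covering in Proposition
\ref{cover} loses too much to prove this.

\medskip\noindent\textbullet\quad
Alphabets whose size grows with $n$ lie between the setting of \cite{HL} and
ours. It is natural to conjecture an Airy limit for uniformly mixing, doubly
stochastic chains whose transition probabilities are at most a constant times
the inverse of the alphabet size, however slowly that size tends to infinity.

\medskip\noindent\textbullet\quad
When (T) fails because letters are repeated, as for lazy or Metropolis chains,
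the problem becomes a last passage model with random weights. The centering can
then change, and a comparison with the Poisson process cannot hold in the present
form.

\medskip\noindent\textbullet\quad
Our estimates concern a fixed number of rows. Whether the local statistics in the
bulk of the diagram are also those of the Plancherel measure remains open.

\begin{thebibliography}{99}

\bibitem{AGG} Arratia, R., Goldstein, L., and Gordon, L.,
``Two moments suffice for Poisson approximations: the Chen--Stein method,''
{\it Ann. Probab.}, vol. 17, pp. 9--25, 1989.

\bibitem{BDJ} Baik, J., Deift, P., and Johansson, K.,
``On the distribution of the length of the longest increasing subsequence of
random permutations,'' {\it J. Amer. Math. Soc.}, vol. 12, pp. 1119--1178, 1999.

\bibitem{BS} Baik, J. and Suidan, T.,
``A GUE central limit theorem and universality of directed first and last passage
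site percolation,'' {\it Int. Math. Res. Not.}, no. 6, pp. 325--337, 2005.

\bibitem{BM} Bodineau, T. and Martin, J.,
``A universality property for last-passage percolation paths close to the axis,''
{\it Electron. Comm. Probab.}, vol. 10, pp. 105--112, 2005.

\bibitem{BOO} Borodin, A., Okounkov, A., and Olshanski, G.,
``Asymptotics of Plancherel measures for symmetric groups,''
{\it J. Amer. Math. Soc.}, vol. 13, pp. 481--515, 2000.

\bibitem{Br} Bradley, R.C.,
``Basic properties of strong mixing conditions. A survey and some open
questions,'' {\it Probab. Surveys}, vol. 2, pp. 107--144, 2005.

\bibitem{Ch} Chatterjee, S.,
``A general method for lower bounds on fluctuations of random variables,''
{\it Ann. Probab.}, vol. 47, pp. 2140--2171, 2019.

\bibitem{ChG} Chistyakov, G.P. and G\"otze, F.,
``Distribution of the shape of Markovian random words,''
{\it Probab. Theory Related Fields}, vol. 129, pp. 18--36, 2004.

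\bibitem{DV} Dauvergne, D. and Vir\'ag, B.,
``The scaling limit of the longest increasing subsequence.''
(Preprint: arXiv:2104.08210)

\bibitem{DEP} Dembin, B., Elboim, D., and Peled, R.,
``Coalescence of geodesics and the BKS midpoint problem in planar first-passage
percolation,'' {\it Geom. Funct. Anal.}, vol. 34, pp. 733--797, 2024.

\bibitem{DZ} Deuschel, J.-D. and Zeitouni, O.,
``Limiting curves for i.i.d.\ records,''
{\it Ann. Probab.}, vol. 23, pp. 852--878, 1995.

\bibitem{Gr} Greene, C.,
``An extension of Schensted's theorem,''
{\it Adv. Math.}, vol. 14, pp. 254--265, 1974.

\bibitem{HK} Houdr\'e, C. and Kidonakis, D.,
``Markovian random words, a Gaussian random matrix model and beyond.''
(Preprint: arXiv:2610.12950)

\bibitem{HL} Houdr\'e, C. and Litherland, T.J.,
``On the limiting shape of Markovian random Young tableaux.''
(Preprint: arXiv:0810.2982) See also ``On the limiting shape of Young diagrams
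associated with Markov random words,''
{\it Markov Process. Related Fields}, vol. 26, pp. 779--838, 2020.

\bibitem{IK} Iosifescu, M. and Kraaikamp, C.,
{\it Metrical Theory of Continued Fractions}. Dordrecht: Kluwer, 2002.

\bibitem{INN} Iwao, S., Nakamura, F., and Nakano, Y.,
``Longest increasing subsequences of dyadic-type chaotic orbits.''
(Preprint: arXiv:2608.24575)

\bibitem{Jo} Johansson, K.,
``Discrete orthogonal polynomial ensembles and the Plancherel measure,''
{\it Ann. of Math. (2)}, vol. 153, pp. 259--296, 2001.

\bibitem{Jo2} Johansson, K.,
``Transversal fluctuations for increasing subsequences on the plane,''
{\it Probab. Theory Related Fields}, vol. 116, pp. 445--456, 2000.

\bibitem{Ka} Kammoun, M.S.,
``Monotonous subsequences and the descent process of invariant random
permutations,'' {\it Electron. J. Probab.}, vol. 23, paper 118, 2018.

\bibitem{Ku} Kuperberg, G.,
``Random words, quantum statistics, central limits, random matrices,''
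{\it Methods Appl. Anal.}, vol. 9, pp. 99--118, 2002.

\bibitem{LP} Last, G. and Penrose, M.,
{\it Lectures on the Poisson Process}. Cambridge University Press, 2018.

\bibitem{MT} Meyn, S.P. and Tweedie, R.L.,
{\it Markov Chains and Stochastic Stability}, second ed.
Cambridge University Press, 2009.

\bibitem{MVV} Mulmuley, K., Vazirani, U.V., and Vazirani, V.V.,
``Matching is as easy as matrix inversion,''
{\it Combinatorica}, vol. 7, pp. 105--113, 1987.

\bibitem{Ne} Newman, C.M.,
``A surface view of first-passage percolation,'' in
{\it Proceedings of the International Congress of Mathematicians (Z\"urich,
1994)}, pp. 1017--1023, Basel: Birkh\"auser, 1995.

\bibitem{Ok} Okounkov, A.,
``Random matrices and random permutations,''
{\it Int. Math. Res. Not.}, no. 20, pp. 1043--1095, 2000.

\bibitem{TW} Tracy, C.A. and Widom, H.,
``On the distributions of the lengths of the longest monotone subsequences in
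random words,'' {\it Probab. Theory Related Fields}, vol. 119, pp. 350--380, 2001.

\end{thebibliography}
\end{document}
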